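\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\newcommand{\OQ}{\mathrm{O}(Q)}

\begin{document}

\title{Ping-pong on quadrics over a nonarchimedean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every nonarchimedean local field, and for every $n\geq 1$, we exhibit an affine quadric of Witt index $n$, a form of $\mathrm{SO}_{2n+2}/\mathrm{SO}_{2n+1}$, on which a free group acts properly discontinuously and cocompactly. If the field is $p$-adic and $n\geq 3$, no reductive subgroup acts properly and cocompactly on this quadric. Hence the $p$-adic form of Kobayashi's conjecture, that a reductive homogeneous space with a compact quotient has a standard one, fails over every $p$-adic field. In residue characteristic $2$ we also determine which quadrics of even Witt index have compact quotients.
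\end{abstract}

\maketitle

Throughout, $k$ is a nonarchimedean local field and $(V,Q)$ is a quadratic space over $k$ whose polar form $b(v,w)=Q(v+w)-Q(v)-Q(w)$ is nondegenerate. We fix a Witt decomposition
\[
V=k^n\oplus k^n\oplus W,\qquad Q(x,y,z)=x_1y_1+\dots+x_ny_n+Q(z),
\]
with $W$ anisotropic and $n\geq 1$. Given $c\in k^\times$, let $X=\{v\in V : Q(v)=c\}$, and let $G$ be the group of $k$-points of $\mathrm{SO}(Q)$. A \emph{compact quotient} of $X$ is a quotient by a discrete subgroup of $G$ acting properly discontinuously and cocompactly. Our main result produces such quotients for all $n$.

\begin{theorem}\label{thm:main}
Suppose that $W$ is a ramified separable quadratic extension $K$ of $k$, equipped with its norm form, and that $c$ is not a norm from $K$. Then some finitely generated free subgroup of $G$ acts freely, properly discontinuously and cocompactly on $X$. Every torsion-free cocompact lattice of $G$ contains such a subgroup.
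\end{theorem}

\begin{remark}
Every $k$ has such an extension $K$, and the norms have index $2$ in $k^\times$ by local class field theory. For $k=\mathbb{Q}_p$ with $p$ odd, an example is
\[
x_1y_1+\dots+x_ny_n+z_1^2+pz_2^2=c,
\]
where $c$ is a nonsquare unit. In characteristic $0$, the group $G$ has torsion-free cocompact lattices by \cite{BH} and Selberg's lemma.
\end{remark}

The classical way to find a compact quotient of a reductive homogeneous space $G/H$, due to Kulkarni \cite{Kul} and Kobayashi \cite{Kob}, is to take a cocompact lattice in a reductive subgroup that acts properly and cocompactly on $G/H$. Such quotients are called \emph{standard}. Kobayashi conjectured that if $G/H$ has a compact quotient, then it has a standard one; see \cite[Conj.~3.3.10]{KY}. The conjecture was stated for real groups, but it makes sense over any local field, and this is the generality in which proper actions are studied by Benoist \cite{Ben} and Kassel \cite{Kas08,Kas12}. Over nonarchimedean fields, Kassel described the compact quotients of rank-one group manifolds, such as the three-dimensional quadric $\mathrm{SL}_2(k)$ \cite{Kas10}, and showed that standard quotients coming from rank-one subgroups can be deformed \cite{Kas12}. Those constructions take place in spaces that have standard quotients. Ours do not.

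\begin{theorem}\label{thm:nonstandard}
Suppose that $k$ has characteristic $0$, that $d=\dim W\geq 1$, and that $n-1>d(d-1)/2$. Then there is no reductive $k$-subgroup $\mathbf{L}$ of $\mathrm{SO}(Q)$ such that $\mathbf{L}(k)$ acts properly and cocompactly on $X$.
\end{theorem}

By Witt's theorem, the quadric of Theorem~\ref{thm:main} is a symmetric space $G/H$, where $H$ is a form of $\mathrm{SO}_{2n+1}$. Taking $d=2$ gives the following.

\begin{corollary}\label{cor:kobayashi}
The analogue of Kobayashi's conjecture is false over every finite extension $k$ of $\mathbb{Q}_p$. For each $n\geq 3$, the symmetric space of Theorem~\ref{thm:main} has compact quotients, but no standard ones.
\end{corollary}

We know of no earlier example, over any local field, of a reductive homogeneous space with this property. In residue characteristic $2$ there are more.

\begin{theorem}\label{thm:dyadic}
Suppose that $k$ has residue characteristic $2$, and that $n$ is even or $\dim W=3$. Then $X$ has a compact quotient if and only if $W$ does not represent $c$.
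\end{theorem}

For instance, the four-dimensional quadric $x_1y_1+x_2y_2+z^2=-1$ over $\mathbb{Q}_2$ has compact quotients, and by Theorem~\ref{thm:nonstandard} none is standard.

The real picture is very different. The real counterpart $x_1y_1+\dots+x_ny_n+|z|^2=-1$ of the quadric in Theorem~\ref{thm:main} is the pseudo-Riemannian hyperbolic space $\mathbb{H}^{n+2,n-1}$, which has no compact quotient for odd $n\geq 3$, by work of Tholozan \cite{Tho} and Morita \cite{Mor}. The space form conjecture \cite{KY} predicts that a noncompact real quadric can have a compact quotient only in Witt index $1$, $2$, $4$ or $8$. Our argument says nothing about the real conjectures. It also leaves undecided most quadrics not covered by Theorems~\ref{thm:main} and~\ref{thm:dyadic}, and we prove Theorem~\ref{thm:nonstandard} only in characteristic $0$.

One step in the proof of Theorem~\ref{thm:main} echoes the construction by Douba, Kubrak and Tsouvalas \cite{DKT} of $\mathbb{Z}^2*\mathbb{Z}$ in lattices of $\mathrm{SL}_3(k)$. They define ping-pong sets by congruence conditions, and force the valuations of competing quantities into different residue classes, so that those quantities can never agree. We stagger the valuations of all the coordinates of $V$ in this way. At most three coordinates can then have the same size, and the resulting ties are resolved on a projective line or a conic over the residue field. The ping-pong sets so obtained are not only disjoint but fill the whole null cone, and this is what gives cocompactness. That compact quotients are governed by partitions of the null cone into linear subspaces is familiar over $\mathbb{R}$; see Kassel--Tholozan \cite{KT} and Kassel--Morita--Tholozan \cite{KMT}.

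We now set up notation. Let $\mathcal{O}$ be the ring of integers of $k$, let $\pi$ be a uniformizer, let $\mathbb{F}$ be the residue field, of order $q$, and normalize the valuation by $\val\pi=1$. We write $\OQ$ for the group of $k$-points of the orthogonal group. A vector $v$ is \emph{singular} if $Q(v)=0$.

Norms are written additively, as in \cite{GI}. Thus a \emph{norm} is a map $\nu:V\to\mathbb{R}\cup\{\infty\}$, finite away from $0$, with $\nu(v+w)\geq\min\{\nu(v),\nu(w)\}$ and $\nu(sv)=\val s+\nu(v)$ for $s\in k$. For $g\in\OQ$ we put $g\nu=\nu\circ g^{-1}$. The \emph{leading term} $\bar v$ of a vector with $\nu(v)=\lambda$ is its image in the $\mathbb{F}$-vector space $\gr_\lambda=\{\nu\geq\lambda\}/\{\nu>\lambda\}$. Since $W$ is anisotropic, Hensel's lemma gives $2\val b(z,z')\geq\val Q(z)+\val Q(z')$ for $z,z'\in W$. In particular, $\frac12\val Q$ is a norm on $W$.

Let $e_1,\dots,e_n$ and $f_1,\dots,f_n$ be the standard bases of the two copies of $k^n$. Choose $\delta>0$ such that $1/(2\delta)$ is an integer, and choose $r_1,\dots,r_n\in2\delta\mathbb{Z}$. For $t\in[0,\delta]$, set
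\[
\nu_t(x,y,z)=\min_i\big\{\val x_i+r_i+t,\ \ \val y_i-r_i-t,\ \ \tfrac12\val Q(z)\big\}.
\]
These norms, and their translates under $\OQ$, satisfy
\begin{equation}\label{eq:basic}
\val Q(v)\geq2\nu(v),\qquad\val b(v,w)\geq\nu(v)+\nu(w).
\end{equation}
We call a nonzero vector $v$ \emph{$\nu$-singular} if the first inequality is strict.

For $v\neq 0$ we have $\nu_t(v)=\min\{\alpha+t,\beta-t,\zeta\}$, where $\alpha,\beta\in2\delta\mathbb{Z}\cup\{\infty\}$ and $\zeta\in\delta\mathbb{Z}\cup\{\infty\}$. For $0<t<\delta$ the finite terms of this minimum lie in different classes modulo $\delta$, so one and the same term is strictly smallest on the whole open interval. If it is $\zeta$, then $\val\sum x_iy_i\geq\alpha+\beta>2\zeta$. Hence
\begin{equation}\label{eq:edge}
\nu_\delta(v)-\nu_0(v)=\pm\delta\qquad\text{or}\qquad\nu_\delta(v)=\nu_0(v)=\tfrac12\val Q(v).
\end{equation}

For $t\in\{0,\delta\}$, our ping-pong set is the cone
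\[
\Omega_t=\{v\neq0 : \nu_{\delta-t}(v)>\nu_t(v)\}.
\]
It is nonempty, and by \eqref{eq:basic} it consists of $\nu_t$-singular vectors. A \emph{star at $t$} is a finite set $\mathcal{S}_t\subset\OQ$ of elements preserving $\nu_t$ such that the cones $g\Omega_t$, for $g\in\mathcal{S}_t$, partition the set of $\nu_t$-singular vectors.

We build stars from Eichler transformations. For $e$ singular and $w\in e^\perp$, the map
\[
E(e,w):v\longmapsto v+b(v,e)\,w-b(v,w)\,e-Q(w)\,b(v,e)\,e
\]
is an isometry with inverse $E(e,-w)$. By \eqref{eq:basic}, it preserves $\nu_t$ if $\nu_t(e)+\nu_t(w)\geq0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta=1/(2n)$ and $r_i=i/n$. We claim that there is a star at each $t\in\{0,\delta\}$. Granting this, the subgroup we want is provided by Proposition~\ref{prop:tree} and Remark~\ref{rem:trees} below, since $W$ does not represent $c$.

To prove the claim, fix $t$, and write $\nu=\nu_t$, $\nu'=\nu_{\delta-t}$ and $D=t+2\delta\mathbb{Z}$. The set $D$ is invariant under negation and under integer translations. Let $\varpi$ be a uniformizer of $K$. Since $K$ is ramified, we may take $\pi=Q(\varpi)$. Put $z_0=1$ and $z_{1/2}=\varpi$. These vectors form a basis of $K$, and $Q(z_\lambda)=\pi^{2\lambda}$.

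The $r_i$ represent each class of $2\delta\mathbb{Z}/\mathbb{Z}$ exactly once. So for each $\lambda\in D$, exactly one vector of the form $\pi^me_i$, and exactly one of the form $\pi^mf_i$, has norm $\nu$ equal to $\lambda$. Call these $a_\lambda$ and $a'_\lambda$, in this order if $t=0$ and in the opposite order if $t=\delta$. In both cases
\[
\nu'(a_\lambda)=\lambda+\delta,\qquad\nu'(a'_\lambda)=\lambda-\delta,\qquad
b(a_\lambda,a'_\mu)=\begin{cases}\pi^{\lambda+\mu}&\text{if }\lambda+\mu\in\mathbb{Z},\\0&\text{otherwise,}\end{cases}
\]
and $\nu'=\nu$ on $K$.

All the sets under consideration are invariant under multiplication by $\pi$, so we need only consider vectors $v$ for which $\lambda=\nu(v)$ lies in $(-\frac12,\frac12]$. The space $\gr_\lambda$ has a basis consisting of the leading terms of $a_\lambda$ and $a'_\lambda$, if $\lambda\in D$, together with that of $z_\lambda$, if $\lambda\in\{0,\frac12\}$. There are three cases.
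\begin{itemize}
\item If $\lambda\notin D$, then $\bar v$ is a multiple of $\bar z_\lambda$, and $v$ is not $\nu$-singular.
\item If $\lambda\in D\smallsetminus\{0,\frac12\}$, then $2\lambda\notin\mathbb{Z}$, so $v$ is automatically $\nu$-singular. Let $\mathcal{C}_\lambda$ be the projective line $\mathbb{P}(\gr_\lambda)$.
\item If $\lambda\in D\cap\{0,\frac12\}$ and $\bar v=\xi\bar a_\lambda+\eta\bar a'_\lambda+\theta\bar z_\lambda$, then by \eqref{eq:basic} the reduction of $\pi^{-2\lambda}Q(v)$ is $\xi\eta+\theta^2$. Let $\mathcal{C}_\lambda\subset\mathbb{P}(\gr_\lambda)$ be the conic $\xi\eta+\theta^2=0$.
\end{itemize}
Thus $v$ is $\nu$-singular if and only if $\lambda\in D$ and $[\bar v]\in\mathcal{C}_\lambda$. The point of the construction is that every $\mathcal{C}_\lambda$, line or conic, has exactly $q+1$ points.

Next, $v\in\Omega_t$ if and only if $\lambda\in D$ and $[\bar v]=[\bar a_\lambda]$. Indeed, if this condition holds, then the components of $v$ in the span of the $a_\mu$, in the span of the $a'_\mu$, and in $K$ have norm $\nu$ at least $\lambda$, $\lambda+2\delta$ and $\lambda+\delta$ respectively, so that $\nu'(v)\geq\lambda+\delta$. If it fails, then one of the last two components has norm $\lambda$, so that $\nu'(v)\leq\lambda$.

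It therefore suffices to find $q+1$ isometries preserving $\nu$ which, for all $\lambda\in D\cap(-\frac12,\frac12]$ at once, carry $[\bar a_\lambda]$ to the $q+1$ points of $\mathcal{C}_\lambda$. For $s\in\mathcal{O}$ and $\lambda\in D\cap[0,\frac12]$, put
\[
E_{\lambda,s}=\begin{cases}E(a_\lambda,-s\,a_{-\lambda})&\text{if }0<\lambda<\frac12,\\[2pt]
E(a_\lambda,s\,\pi^{-2\lambda}z_\lambda)&\text{if }\lambda\in\{0,\frac12\}.\end{cases}
\]
These isometries preserve $\nu$. In the first case, $E_{\lambda,s}$ sends $a'_{\pm\lambda}$ to $a'_{\pm\lambda}\pm sa_{\pm\lambda}$. In the second, it sends $a'_\lambda$ to $a'_\lambda+sz_\lambda-s^2a_\lambda$. Moreover, the image of $E_{\lambda,s}-1$ is spanned by vectors whose norms lie in $\pm\lambda+\mathbb{Z}$, so $E_{\lambda,s}$ acts trivially on $\gr_\mu$ for $\mu\notin\pm\lambda+\mathbb{Z}$.

Let $u_s$ be the product of the $E_{\lambda,s}$ over $\lambda\in D\cap[0,\frac12]$, in any order. As $s$ runs through a set $R\subset\mathcal{O}$ of representatives of $\mathbb{F}$, the point $u_s[\bar a'_\lambda]$ runs exactly once through $\mathcal{C}_\lambda\smallsetminus\{[\bar a_\lambda]\}$, for each $\lambda\in D\cap(-\frac12,\frac12]$. Finally, let $\sigma$ be the isometry that exchanges $a_\lambda$ and $a'_\lambda$ for all $\lambda\in D$ and fixes $K$ pointwise. It preserves $\nu$, and $\{1\}\cup\{u_s\sigma : s\in R\}$ is a star at $t$.
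\end{proof}

In residue characteristic $2$, finite geometry can take the place of the staggering. A \emph{spread} of a quadratic form over $\mathbb{F}$ is a family of maximal totally singular subspaces that partition the nonzero singular vectors. We use the following theorem of Dye and Thas \cite{Dye,Thas}. \emph{Let $q$ be even, and consider the orthogonal sum of $n$ hyperbolic planes and an anisotropic form over $\mathbb{F}$. This form has a spread if the anisotropic form is nonzero, and also if $n$ is even.}

\begin{proof}[Proof of Theorem~\ref{thm:dyadic}]
Suppose first that $Q(z)=c$ for some $z\in W$. Then $z$ is fixed by a maximal split torus $A$ of $G$. By the Cartan decomposition \cite{BrT}, we have $G=CAC$ for some compact set $C=C^{-1}$, so every $g\in G$ satisfies $gCz\cap Cz\neq\emptyset$. Hence only finite subgroups act properly discontinuously on the noncompact space $X$. This is the Calabi--Markus phenomenon \cite{CM,Kob}.

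Now suppose that $W$ does not represent $c$. Take $\delta=\frac12$ and all $r_i=0$. As before, it is enough to find a star at each $t\in\{0,\frac12\}$. Put $(a_i,a_i')=(e_i,f_i)$ if $t=0$, and $(a_i,a'_i)=(\pi f_i,e_i)$ if $t=\frac12$. These vectors have norm $\nu_t$ equal to $t$, and $b(a_i,a_i')=\pi^{2t}$.

A vector whose norm is not in $t+\mathbb{Z}$ has its leading term in $W$, so it is not $\nu_t$-singular. On $\gr_t$, the form $\pi^{-2t}Q$ induces a quadratic form $\bar Q$. It is the sum of the $n$ hyperbolic planes $\langle\bar a_i,\bar a'_i\rangle$ and an anisotropic form coming from $W$, of dimension $d_t$, say. A vector $v$ of norm $t$ is $\nu_t$-singular if and only if $\bar Q(\bar v)=0$, and it lies in $\Omega_t$ if and only if $\bar v\in\bar L_0:=\langle\bar a_1,\dots,\bar a_n\rangle$. We have $d_0+d_{1/2}=\dim W$, and $d_t\leq2$ because $\mathbb{F}$ is finite. So our hypothesis implies that $n$ is even or $d_t\geq1$, and $\bar Q$ has a spread.

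It remains to see that each maximal totally singular subspace $\bar L$ of $\gr_t$ is the image of $\bar L_0$ under an isometry preserving $\nu_t$, since one such isometry for each member of the spread gives a star. A nonzero vector of $\bar L$ has a nonzero coordinate along some $\bar a_i$ or $\bar a'_i$. After permuting the hyperbolic planes and exchanging $a_1$ with $a_1'$ if necessary, we may assume that $\bar L$ contains $\bar a_1+\bar w-\bar Q(\bar w)\bar a_1'$, where $w\in\langle a_1,a_1'\rangle^\perp$ and $\nu_t(w)\geq t$. This vector is the image of $\bar a_1$ under $E(a_1',\pi^{-2t}w)$, so we may assume that $\bar a_1\in\bar L$. Then $\bar L=\mathbb{F}\bar a_1\oplus\bar L'$, where $\bar L'$ has no component along $\bar a_1$ or $\bar a_1'$. We conclude by induction on $n$, working in $\langle a_1,a_1'\rangle^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonstandard}]
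Suppose that $L=\mathbf{L}(k)$ acts properly and cocompactly on $X$. We may assume that $\mathbf{L}$ is connected. Let $\mathbf{A}$ be a maximal split torus of $\mathbf{L}$. By \cite{BrT}, we have $L=C\mathbf{A}(k)C$ for some compact $C\subset L$. Since $X$ is noncompact, $\mathbf{A}$ is nontrivial.

We first show that $\mathbf{A}$ has dimension $1$. The fixed space of a nontrivial cocharacter of $\mathbf{A}$ is nondegenerate, and by properness it does not represent $c$. It is therefore anisotropic. If $\dim\mathbf{A}\geq2$, then some nontrivial cocharacter is orthogonal to a nonzero weight of $V$ and fixes the corresponding weight vectors. These are singular, a contradiction. So we may fix an isomorphism $\chi:\mathbb{G}_m\to\mathbf{A}$ and write $V=V^-\oplus V^0\oplus V^+$ according to the signs of the weights. The spaces $V^\pm$ are totally singular and dual to each other, and $V^0$ is anisotropic. Hence $\dim V^\pm=n$ and $\dim V^0=d$.

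Next we show that every singular vector $v\neq0$ lies in an $L$-translate of $V^+$ or $V^-$. Choose a singular $v'$ with $b(v,v')=1$. The vectors $v_j=\pi^{-j}v+c\pi^jv'$ lie in $X$. By cocompactness, $v_j=\kappa_j\chi(s_j)w_j$ with $\kappa_j\in C$, $s_j\in k^\times$, and $w_j$ bounded. Pass to a subsequence along which $\kappa_j\to\kappa$ and either $\val s_j\leq0$ for all $j$ or $\val s_j\geq0$ for all $j$. In the first case, the component of $\chi(s_j)w_j$ in $V^-\oplus V^0$ stays bounded, so that $\kappa^{-1}v=\lim\pi^j\chi(s_j)w_j\in V^+$. In the second case, $\kappa^{-1}v\in V^-$.

Since $V^+\cup V^-$ does not contain all singular vectors, $\mathbf{A}$ is not central in $\mathbf{L}$. We now use the structure theory of \cite{BT}. Let $P$ be the minimal parabolic subgroup of $L$ that preserves $V^+$ and contains $\mathbf{A}(k)$, chosen so that the Lie algebra $\mathfrak{u}$ of its unipotent radical $U$ has positive weights. Then $\mathfrak{u}=\mathfrak{u}_\alpha\oplus\mathfrak{u}_{2\alpha}$, where $\alpha$ is the simple relative root. Over $\bar k$, every simple root restricts to $0$ or $\alpha$, so $\mathfrak{u}_\alpha$ generates $\mathfrak{u}$. That is,
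\begin{equation}\label{eq:bracket}
\mathfrak{u}_{2\alpha}=[\mathfrak{u}_\alpha,\mathfrak{u}_\alpha].
\end{equation}
We also have $L=P\sqcup U\tau P$, where $\tau$ exchanges $V^+$ and $V^-$. Hence every singular vector outside $V^+$ lies in $uV^-$ for some $u\in U$. If $u\in U$ is nontrivial, then $\tau^{-1}u\tau\in P\tau P$, and so $uV^-\cap V^-=0$.

Let $\lambda$ be the smallest positive weight of $V$, and let $x\neq0$ have weight $-\lambda$. Let $Y$ be the set of singular vectors whose component in $V^-$ is $x$. It is defined by the equation $b(x,v^+)+Q(v^0)=0$, so it is a $k$-manifold with tangent space $V^0\oplus(V^+\cap x^\perp)$ at $x$. For $u\in U$, the map $u-1$ strictly raises weights, so $Ux\subset Y$. Conversely, any $v\in Y$ can be written as $ux'$ with $u\in U$ and $x'\in V^-$. The lowest-weight component of $x'$ is that of $v$, namely $x$. Since $-\lambda$ is the largest negative weight, $x'=x$.

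Thus $u\mapsto ux$ is a bijection from $U$ to $Y$. It has constant rank, being an orbit map. As $k$ has characteristic $0$, its differential
\[
\mathfrak{u}\longrightarrow V^0\oplus(V^+\cap x^\perp),\qquad\xi\longmapsto\xi x,
\]
is an isomorphism. This map lowers weights by $\lambda$. So $\mathfrak{u}$ has the weight $\lambda$ with multiplicity $d\geq1$, and its other $n-1$ weights, counted with multiplicity, are larger. It follows that $\dim\mathfrak{u}_\alpha=d$ and $\dim\mathfrak{u}_{2\alpha}=n-1$. Now \eqref{eq:bracket} gives $n-1\leq d(d-1)/2$, contrary to our hypothesis.
\end{proof}

\begin{remark}
The bound $n\geq3$ in Corollary~\ref{cor:kobayashi} is sharp. For $n=1$, the group $G$ itself acts properly on $X$. For $n=2$, the form $Q$ comes from a Hermitian form on $K^3$, whose unitary group acts transitively on $X$ with compact stabilizers.
\end{remark}

\section{Trees of norms}

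In this section we fix $\delta$ and the $r_i$, and assume that we are given stars $\mathcal{S}_0$ and $\mathcal{S}_\delta$. A \emph{tree of norms} is a tree $T$ in which each vertex $p$ carries a type in $\{0,\delta\}$ and a norm $\nu^p$, subject to two conditions. Adjacent vertices have different types. For each vertex $p$ of type $t$, there are $g\in\OQ$ and a bijection $s\mapsto p_s$ from $\mathcal{S}_t$ to the set of neighbors of $p$ such that
\[
\nu^p=g\nu_t\qquad\text{and}\qquad\nu^{p_s}=gs\nu_{\delta-t}\quad\text{for all }s\in\mathcal{S}_t.
\]
In particular, $T$ is locally finite, and the two ends of any edge carry the norms $g\nu_0$ and $g\nu_\delta$ for some $g\in\OQ$.

\begin{proposition}\label{prop:tree}
Suppose that $W$ does not represent $c$. Let $\Gamma$ be a group acting freely on a tree of norms $T$, preserving types and with finitely many orbits of vertices. Let $\rho:\Gamma\to\OQ$ be a homomorphism such that $\nu^{\gamma p}=\rho(\gamma)\nu^p$ for all $\gamma\in\Gamma$ and all vertices $p$. Then $\Gamma$ is free of finite rank, $\rho$ is injective with discrete image, and $\rho(\Gamma)$ acts freely, properly discontinuously and cocompactly on $X$.
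\end{proposition}

\begin{proof}
For $v\neq0$, define a height function on the vertices of $T$ by $h_v(p)=\nu^p(v)$. By \eqref{eq:basic} we have $h_v\leq\frac12\val Q(v)$. Call $p$ a \emph{summit} for $v$ if equality holds at $p$. If $p$ is not a summit, then $v$ is $\nu^p$-singular. By the definition of a star, exactly one neighbor of $p$ is then higher than $p$. By \eqref{eq:edge}, that neighbor is higher by $\delta$, and all the others are lower by $\delta$.

A descending step never arrives at a summit. Consequently,
\begin{itemize}
\item[($*$)] once a geodesic path in $T$ descends, it descends by $\delta$ at every later step.
\end{itemize}
In particular, the minimum of $h_v$ on a geodesic segment is attained at an endpoint.

We first prove cocompactness. Let $v\in X$. Starting from any vertex and always moving to the higher neighbor, we reach a summit after finitely many steps, because $h_v\leq\frac12\val c$. Let $\Phi$ be a finite set of representatives for the orbits of vertices. Some $\gamma\in\Gamma$ moves this summit into $\Phi$, and then $\rho(\gamma)v$ lies in the compact set
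\[
\bigcup_{p\in\Phi}\big\{w\in X : \nu^p(w)\geq\tfrac12\val c\big\}.
\]

Now suppose that the action of $\Gamma$ on $X$ is not properly discontinuous. Then there are distinct $\gamma_i\in\Gamma$ and vectors $v_i\in X$ such that $v_i$ and $\rho(\gamma_i)v_i$ remain bounded. Fix a vertex $o$. There is $B\in\mathbb{R}$ such that $h_{v_i}\geq B$ at both $o$ and $\gamma_i^{-1}o$, and hence on the segment joining them. The lengths of these segments tend to infinity. Translate each segment by an element of $\Gamma$ so that a vertex nearest its midpoint lies in $\Phi$, and translate $v_i$ accordingly. The translated vectors are bounded. Passing to a subsequence and taking limits, we obtain a vector $v\in X$ and a bi-infinite geodesic $(p_j)_{j\in\mathbb{Z}}$ with $h_v(p_j)\geq B$ for all $j$.

We have $\nu_\delta=\nu_0+\delta$ on $\langle e_1,\dots,e_n\rangle$, and $\nu_0=\nu_\delta+\delta$ on $\langle f_1,\dots,f_n\rangle$. So for each $j$ there is a totally singular subspace $L_j$ of dimension $n$ such that $h_w(p_{j+1})=h_w(p_j)+\delta$ for all nonzero $w\in L_j$. Applying ($*$) to the reversed path gives $h_w(p_{i+1})=h_w(p_i)+\delta$ for all $i\leq j$. Let $L^+$ be an accumulation point of the $L_j$ in the Grassmannian as $j\to+\infty$. Norms are locally constant away from $0$, so
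\[
h_w(p_j)=h_w(p_0)+j\delta\qquad\text{for all }j\in\mathbb{Z}\text{ and all nonzero }w\in L^+.
\]
In the same way we find a totally singular subspace $L^-$ of dimension $n$ such that $h_w(p_j)=h_w(p_0)-j\delta$ for all $j$ and all nonzero $w\in L^-$.

These formulas show that $L^+\cap L^-=0$. No nonzero $w\in L^+$ is orthogonal to $L^-$, since otherwise $L^-\oplus kw$ would be totally singular of dimension $n+1$. Thus $L^+\oplus L^-$ is a sum of $n$ hyperbolic planes. By Witt's cancellation theorem, its orthogonal complement is isometric to $W$. On the other hand, for nonzero $w\in L^\pm$, \eqref{eq:basic} gives
\[
\val b(v,w)\geq h_v(p_j)+h_w(p_j)\longrightarrow\infty\qquad\text{as }j\to\pm\infty.
\]
So $v$ lies in that orthogonal complement, and $W$ represents $Q(v)=c$. This is a contradiction.

The action is therefore properly discontinuous. The group $\Gamma$ is the fundamental group of a finite graph, so it is free of finite rank, and in particular torsion-free. Its point stabilizers in $X$ are finite, hence trivial. The remaining assertions follow.
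\end{proof}

\begin{remark}\label{rem:trees}
To finish the proofs of Theorems~\ref{thm:main} and~\ref{thm:dyadic}, we must produce $T$, $\Gamma$ and $\rho$ as in Proposition~\ref{prop:tree}. The group $\rho(\Gamma)\cap G$, which has index at most $2$ in $\rho(\Gamma)$, is then the required subgroup.

Take a finite connected bipartite graph whose vertices of type $t$ have valence $|\mathcal{S}_t|$, for example a complete bipartite graph. At each vertex of type $t$, label the incident edges bijectively by $\mathcal{S}_t$. To an oriented edge with label $s$ at its origin and label $s'$ at its end, assign the element $s(s')^{-1}$. Let $T$ be the universal cover of the graph and $\Gamma$ its fundamental group. Let $g_p$ be the product of the elements assigned to the edges of the path from a base vertex $o$ to $p$. Set $\rho(\gamma)=g_{\gamma o}$, and set $\nu^p=g_p\nu_t$ for $p$ of type $t$. The neighbor of $p$ along the edge labeled $s$ carries the norm $g_ps(s')^{-1}\nu_{\delta-t}=g_ps\nu_{\delta-t}$. So $T$ is a tree of norms, and $\rho$ is as required.

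Now let $\Lambda<G$ be a torsion-free cocompact lattice. To arrange that $\rho(\Gamma)\subset\Lambda$, we use a matching argument in the style of Leighton \cite{Lei}. Let $I<\OQ$ be the compact open subgroup preserving both $\nu_0$ and $\nu_\delta$. The cosets $sI$, for $s\in\mathcal{S}_t$, are distinct, because the cones $s\Omega_t$ are. Call any $\OQ$-translate $\{gsI : s\in\mathcal{S}_t\}$ of this set of cosets a \emph{$t$-block}. It determines the norm $g\nu_t$. Every point of $\OQ/I$ lies in the same number $m_t\geq1$ of $t$-blocks, and this number is finite because the stabilizer of $\nu_t$ is compact and that of a block is open. The group $\Lambda$ acts freely, with finitely many orbits, both on $\OQ/I$ and on the set of $t$-blocks.

Form a graph whose vertices of type $t$ are $m_{\delta-t}$ copies of each $t$-block, each copy carrying the norm of its block. A point of $\OQ/I$ belongs to $m_0m_\delta$ vertices of each type. For each such point, match these two sets of vertices by edges, making the choices $\Lambda$-equivariantly. Then $\Lambda$ acts freely on the resulting graph with finite quotient. Let $T$ be the universal cover of one component, with the norms pulled back. Let $\Gamma$ consist of all lifts to $T$ of elements of $\Lambda$ preserving that component, and let $\rho:\Gamma\to\Lambda$ be the natural map. These data satisfy the hypotheses of Proposition~\ref{prop:tree}.
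\end{remark}

\end{document}
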